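\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\dimH}{\mathrm{dim}_H}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbf{R})}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title[Horocycle orbit closures on regular covers]{The Hausdorff dimensions of horocycle orbit closures on regular covers of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed orientable hyperbolic surface has, for each $d \in [1,3)$, a regular cover carrying a horocycle flow orbit closure of Hausdorff dimension exactly $d$, and that no other dimensions occur for proper orbit closures on regular covers. In particular, the integrality theorem of Farre, Landesberg, and Minsky for infinite cyclic covers does not extend to general deck groups. The proof rests on a metric form of graphical small cancellation over surface groups.
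\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{FLM23,FLM24}, Farre, Landesberg, and Minsky described all orbit closures of the horocycle flow on $\ZZ$-covers of closed hyperbolic surfaces. On the closed surface itself every orbit is dense, by a theorem of Hedlund \cite{H36}. On a $\ZZ$-cover there are proper orbit closures, and none of them is a manifold. Nevertheless, their Hausdorff dimension is always $1$ or $2$.

Without symmetry this integrality fails. Dal'Bo, Farre, Landesberg, and Minsky \cite{DFLM25} constructed surfaces with orbit closures of any dimension in $(1,2)$. On these surfaces the injectivity radius is a proper function, so they are far from being periodic. Dimensions in $(2,3)$ occur on convex cocompact surfaces, but only because the whole non-wandering set, which is an orbit closure, has such a dimension.

This leaves open the case of regular covers of closed surfaces, where invariant measures are known to be rigid: by work of Ledrappier and Sarig \cite{LS07}, on any such cover other than the hyperbolic plane, every ergodic horocycle-invariant Radon measure is quasi-invariant under the geodesic flow. Does cocompact symmetry also force orbit closures to have integer dimension? If not, which dimensions occur? We answer both questions.

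\begin{theorem}
\label{theo:main}
Let $S$ be a closed orientable hyperbolic surface and $d \in [1,3)$. Then there exists a regular cover $\Sigma \to S$ such that the horocycle flow on $T^1\Sigma$ has an orbit closure of Hausdorff dimension $d$.
\end{theorem}

The covers we construct have injectivity radius bounded above and below, and their non-wandering set is all of $T^1\Sigma$. To our knowledge they give the first orbit closures of non-integer dimension on regular covers of closed surfaces. They also appear to give the first orbit closures, on any hyperbolic surface, which have dimension greater than $2$ and are not the whole non-wandering set.

The range in Theorem \ref{theo:main} is optimal. On the hyperbolic plane all horocycles are closed, and on the remaining regular covers the following much easier result applies.

\begin{theorem}
\label{theo:gap}
Let $\Sigma$ be a regular cover of a closed orientable hyperbolic surface which is not simply connected. Then there exists $\sigma > 0$ such that the set of points of $T^1\Sigma$ with non-dense horocycle orbit has Hausdorff dimension $\leq 3 - \sigma$. In particular, so does every proper orbit closure.
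\end{theorem}

The proof of Theorem \ref{theo:main} starts from a geodesic ray and attaches to it infinitely many detours with prescribed initial directions and prescribed excess lengths. The principle that the excess length, or slack, of such detours governs the accumulation of a horocycle comes from \cite{FLM24}, and it is used to design orbit closures in \cite{DFLM25}. The difficulty is that on a regular cover a loop which closes up at one place closes up everywhere. The translated loops could combine into new efficient paths and enlarge the orbit closure, or even make the orbit dense. We show that, under a small cancellation condition, using a translated loop always wastes a definite amount of length. A path of bounded slack therefore differs from a designed path by boundedly many bounded defects, and we show that these defects do not change the dimension.

\subsection*{Open questions.} Our deck groups are defined by infinitely many relations of rapidly growing length. It is natural to ask what happens for tamer groups.

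\begin{question}
Is there a regular cover of a closed hyperbolic surface with finitely presented deck group which has a horocycle orbit closure of non-integer dimension?
\end{question}

\begin{question}
Can the deck group in Theorem \ref{theo:main} be taken to be amenable?
\end{question}

\subsection*{Outline of the paper.} In \S 2 we prove a general result on geodesics in regular covers defined by small cancellation subgroups. It makes no reference to the horocycle flow. In \S 3 we construct suitable subgroups, compute the dimension of the resulting orbit closures, and prove Theorems \ref{theo:main} and \ref{theo:gap}.

\section{Shortcuts in regular covers}

\subsection*{Outline of this section.} We introduce a small cancellation condition for a subgroup $\Lambda$ of a surface group. We then show that the elements of the normal closure of $\Lambda$ which are not in $\Lambda$ give rise to geodesics that can be shortened in the corresponding regular cover. See Theorem \ref{theo:short} and Corollary \ref{cor:move}.

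\subsection*{Statement of main result.} Throughout the paper $\HH$ is the upper half-plane, $o := i \in \HH$, and $S = \Gamma \backslash \HH$, where $\Gamma \subseteq \PSL$ is a torsion-free cocompact lattice. For $g \in \Gamma$ let $\ell(g)$ be its translation length and $\|g\|$ be its operator norm, and write
\[
|g| := \dist(o,go) = 2 \log \|g\|.
\]

Let $\Lambda \subseteq \Gamma$ be a subgroup and $C \subseteq \HH$ be a non-empty, closed, convex, $\Lambda$-invariant set. Such a set contains the axes of all non-trivial elements of $\Lambda$. We say that $(\Lambda,C)$ has \emph{small cancellation} if every $r \in \Lambda \setminus \{1\}$ satisfies the following conditions:
\begin{enumerate}
\item[(a)] $\ell(r) \geq 1000$.
\item[(b)] For every $g \in \Gamma \setminus \Lambda$, every segment of the axis of $r$ contained in the closed $1$-neighborhood of $gC$ has length $\leq \ell(r)/1000$.
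\end{enumerate}

\begin{theorem}
\label{theo:short}
Suppose $(\Lambda,C)$ has small cancellation and let $N$ be the normal closure of $\Lambda$ in $\Gamma$. Let $x,y \in C$ and $n \in N \setminus \Lambda$. Then there exist $p,q \in [x,ny]$ and $n_0 \in N$ such that
\[
\dist(p,q) \geq 3, \qquad \dist(p,n_0 q) \leq \tfrac{2}{3} \cdot \dist(p,q).
\]
\end{theorem}

This is a relative of Greendlinger's lemma \cite{G60}. The hypothesis is modeled on graphical small cancellation \cite{Gr03,Gru15}, and the contacts used below play the role of the contiguity subdiagrams of Olshanskii \cite{O93}. We need a statement about hyperbolic length which allows relators of unbounded size, so we give a direct proof.

\subsection*{Sketch of proof.} The relation $n \in N$ is witnessed by a planar surface whose holes are labeled by elements of $\Lambda$. If there are $m$ holes, the surface is made of $3m$ thin triangles. Thus, apart from a set of length $O(m)$, its boundary is matched with itself along $O(m)$ thin bands, and some hole meets boundedly many bands. If $m$ is minimal, small cancellation forces almost all of this hole to be matched with $[x,ny]$. Going around the hole the short way gives the shortcut.

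\subsection*{Diagrams.} Fix $\Lambda,C,N,x,y,n$ as in Theorem \ref{theo:short}, and let $Z := \Lambda \backslash \HH$ and $\Sigma := N \backslash \HH$. Let $P$ be a closed disc with $m$ holes. Denote its inner boundary circles by $\partial_1,\dots,\partial_m$, and divide its outer boundary into two arcs $\partial_*$ and $\partial_0$ with common endpoints. A \emph{diagram} is a continuous map $f \colon P \to S$, together with lifts $f_j \colon \partial_j \to Z$ of $f|_{\partial_j}$ for $0 \leq j \leq m$, such that $f|_{\partial_*}$ parametrizes the projection of $[x,ny]$ and $f_0$ joins $\Lambda x$ to $\Lambda y$.

Diagrams exist because $n$ is a product of conjugates of elements of $\Lambda$. Fix one with $m$ minimal. If $m = 0$ then $ny \in \Lambda y$, which is impossible because $\Gamma$ acts freely. Thus $m \geq 1$. By minimality, none of the loops $f_1,\dots,f_m$ is null-homotopic. After a homotopy we may assume that $f_0$ is a geodesic segment, possibly constant, and that $f_i$ is a closed geodesic of length $\ell_i \geq 1000$ for $i \geq 1$. All of these curves lie in $\Lambda \backslash C$.

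The group $\pi_1(P)$ is generated by loops around the holes, so $f$ lifts to a map $\hat f \colon P \to \Sigma$. We choose the lift which sends $\partial_*$ to the projection of $[x,ny]$.

Let $\alpha$ be a properly embedded arc of $P$ from $z \in \partial_i$ to $z' \in \partial_j$, where $i \geq 1$ and $j \geq 0$. We say that $\alpha$ is \emph{coherent} if the lift of $f|_\alpha$ to $Z$ which starts at $f_i(z)$ ends at $f_j(z')$.

\begin{proposition}
\label{prop:coherent}
If $\alpha$ is coherent, then $j = i$, and $\alpha$ together with an arc of $\partial_i$ bounds a disc in $P$.
\end{proposition}

\begin{proof}
Cut $P$ along $\alpha$. By coherence, the lifts $f_i$ and $f_j$ extend continuously over the two copies of $\alpha$. If $j \neq i$, the result is a diagram with $m-1$ holes, contradicting minimality. If $j = i$, then $\alpha$ separates $P$ and the piece containing the outer boundary is a diagram. By minimality it has $m$ holes, so the other piece is a disc.
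\end{proof}

\subsection*{Bands.} Place one vertex on each hole and one at each endpoint of $\partial_*$. Decompose $P$ into triangles, with side identifications allowed, using only these $m+2$ vertices. As $\chi(P) = 1-m$, there are $3m$ triangles. After a homotopy relative to $\partial P$ we may assume that $f$ maps every edge to a geodesic segment, and we use $f$ to measure lengths along edges. The boundary of each triangle then lifts to a geodesic triangle in $\HH$, possibly degenerate.

Mark one point on each side of each triangle so that the two subsegments adjacent to any corner have equal length. For a non-degenerate triangle these are the points of tangency of the inscribed circle. Consider a corner whose two subsegments have length $t_0$. For each $0 < t < t_0$ join the two points at distance $t$ from the corner by an arc inside the triangle, called a \emph{rung}. We take the rungs to be pairwise disjoint and to vary continuously with $t$.

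The \emph{width} $\omega(t)$ of a rung is the distance between its endpoints in the lifted triangle. It vanishes if the triangle is degenerate. Otherwise $\sinh(\omega(t)/2)$ is proportional to $\sinh t$, and $\omega(t_0) \leq \log 3$ because inscribed circles have diameter at most $\log 3$. In either case $\omega(t) \leq 2e^{t-t_0}$. As there are $9m$ corners,
\begin{equation}
\label{eq:width}
\sum_{\text{corners}} \int_0^{t_0} \omega(t) \, dt \leq 18m.
\end{equation}

Starting at an interior point $z$ of a boundary edge of positive length, follow consecutive rungs. This process is reversible. It stops only upon returning to $\partial P$ or upon entering a triangle at a marked point, and by reversibility the latter happens for at most $9m$ starting points. Deleting these points and the vertices cuts the boundary edges of positive length into at most $10m+2 \leq 12m$ open intervals.

Let $I$ be one of these intervals. By induction, all its points travel through the same sequence of corners, and the successive images of $I$ are isometric to $I$. By reversibility, the images entering a given triangle through a given side are pairwise disjoint. Hence the process ends after finitely many steps. We obtain a continuous family of properly embedded arcs $\alpha_z$, $z \in I$, which we call a \emph{band}. If $z'$ denotes the other endpoint of $\alpha_z$, then $z \mapsto z'$ maps $I$ isometrically onto one of the intervals. This interval is different from $I$, because $z \mapsto z'$ is an involution without fixed points.

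Lift the restriction of $f$ to the band to $\HH$, and let $\tilde z$ and $\tilde z'$ be the endpoints of the lift of $\alpha_z$. Both move along geodesics at unit speed, so $\dist(\tilde z,\tilde z')$ is a convex function of $z \in I$. Thus
\[
I^* := \{ z \in I \colon \dist(\tilde z,\tilde z') \leq 1 \}
\]
is an interval, possibly empty. We call it a \emph{contact} with the boundary edge that contains the points $z'$.

\begin{proposition}
\label{prop:hole}
For some $i \geq 1$, the contacts with $\partial_*$ contained in $\partial_i$ have total length $> 0.9 \cdot \ell_i$.
\end{proposition}

\begin{proof}
The distance $\dist(\tilde z,\tilde z')$ is at most the sum of the widths of the rungs of $\alpha_z$. Each rung belongs to $\alpha_z$ for at most two values of $z$. By (\ref{eq:width}) and Markov's inequality, the part of $\partial P$ not covered by contacts has length $\leq 36m$. There are at most $12m$ contacts. Hence there exists $i \geq 1$ for which the number of contacts in $\partial_i$ plus the uncovered length of $\partial_i$ is at most $48$.

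Let $I^* \subseteq \partial_i$ be a contact with $\partial_j$, where $0 \leq j \leq m$. We claim that it has length $\leq 2\ell_i/1000$. Choose the lift of the band so that $\tilde z$ projects to $f_i(z) \in Z$. Then $\tilde z$ moves along the axis of an element $r \in \Lambda$ with $\ell(r) = \ell_i$. There exists $g \in \Gamma$, independent of $z$, such that $g^{-1}\tilde z'$ projects to $f_j(z') \in Z$. In particular $\tilde z' \in gC$.

If $g \notin \Lambda$, the claim follows from condition (b). If $g \in \Lambda$, the arcs $\alpha_z$ are coherent. By Proposition \ref{prop:coherent}, $\dist(\tilde z,\tilde z')$ is then the length of an arc of $\partial_i$ from $z$ to $z'$. As $z' \notin I$, every point of $I^*$ is within distance $1$ of an endpoint of $I$. Thus $I^*$ has length $\leq 2$, and the claim follows from condition (a).

It follows that the contacts with $\partial_*$ cover all of $\partial_i$ except for a set of length $\leq 96\ell_i/1000$.
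\end{proof}

\subsection*{Proof of the main result.} The hole we have just found provides the shortcut.

\begin{proof}[Proof of Theorem \ref{theo:short}]
Let $i$ be as in Proposition \ref{prop:hole}. The map $z \mapsto z'$ is injective and preserves length, so it sends the contacts of $\partial_i$ with $\partial_*$ onto a subset of $\partial_*$ of length $> 0.9 \cdot \ell_i$. This subset contains two points corresponding to $p,q \in [x,ny]$ with $\dist(p,q) \geq 0.9 \cdot \ell_i \geq 3$. The projections of $p$ and $q$ to $\Sigma$ are within distance $1$ of the closed curve $\hat f(\partial_i)$, which has length $\ell_i$. Their distance in $\Sigma$ is therefore at most
\[
\ell_i/2 + 2 \leq 0.6 \cdot \ell_i \leq \tfrac{2}{3} \cdot \dist(p,q). \qedhere
\]
\end{proof}

We will use Theorem \ref{theo:short} in the following form, where $D$ is the diameter of $S$.

\begin{corollary}
\label{cor:move}
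Suppose $(\Lambda,C)$ has small cancellation and let $N$ be the normal closure of $\Lambda$. Let $W \in \Gamma$ and suppose $o, Wo \in C$. Then every $\gamma \in NW \setminus \Lambda W$ can be written as $\gamma = geg^{-1}\gamma'$, where $\gamma' \in NW$, $g,e \in \Gamma$, and $\Delta := |\gamma| - |\gamma'|$ satisfy
\[
\Delta \geq 1, \qquad |e| \leq 5\Delta + 2D, \qquad |g| + |g^{-1}\gamma'| \leq |\gamma'| + \Delta + 2D.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{theo:short} to $[o,\gamma o]$ and let $L := \dist(p,q)$. Exchanging $p$ with $q$ and inverting $n_0$ if necessary, assume that $p$ precedes $q$. For $\gamma' := n_0\gamma$ we have
\[
|\gamma'| \leq \dist(o,p) + \dist(p,\gamma' o) \leq \dist(o,p) + \tfrac23 L + \dist(q,\gamma o) = |\gamma| - \tfrac13 L.
\]
Thus $\Delta \geq L/3 \geq 1$. Choose $g \in \Gamma$ with $\dist(go,p) \leq D$ and let $e := g^{-1}n_0^{-1}g$. Then $|e| \leq 2D + \dist(p,n_0p) \leq 2D + 5L/3$. The last inequality of the statement follows from the displayed one.
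\end{proof}

\section{The horocycle flow on regular covers}

\subsection*{Outline of this section.} We construct a small cancellation subgroup $\Lambda \subseteq \Gamma$ and a horocycle whose $\Lambda$-orbit accumulates on a prescribed compact set. We then use Corollary \ref{cor:move} to control its orbit under the normal closure of $\Lambda$. The outcome is Theorem \ref{theo:closure}, from which Theorem \ref{theo:main} follows. We end with the proof of Theorem \ref{theo:gap}.

\subsection*{The space of horocycles.} For a subgroup $N \subseteq \Gamma$, the horocycle flow on $T^1(N \backslash \HH) = N \backslash \PSL$ is the right action of the upper triangular unipotent subgroup $U$. Taking the first column of a matrix identifies $\PSL/U$ with $\V := (\RR^2 \setminus \{0\})/\pm 1$. All vectors and matrices below are understood up to sign.

Let $g \in \PSL$ have first column $v$. In smooth local coordinates, the orbit closure of $Ng$ is the product of an interval with a piece of $\overline{Nv} \subseteq \V$. Taking a product with an interval raises Hausdorff dimension by exactly one \cite[Chapter 7]{F03}, so
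\begin{equation}
\label{eq:dual}
\dimH\left(\overline{NgU}\right) = 1 + \dimH\left(\overline{Nv}\right).
\end{equation}
For $y \in \V$ denote its direction by $[y] \in \mathbf{P}^1(\RR) = \partial\HH$. For every $g \in \PSL$,
\begin{equation}
\label{eq:busemann}
2\log \frac{\|gy\|}{\|y\|} = \lim_{x \to [y]} \big( \dist(o,gx) - \dist(o,x) \big).
\end{equation}

\subsection*{A large free subgroup.} The construction takes place inside a free subgroup of $\Gamma$ provided by the following result.

\begin{proposition}
\label{prop:free}
For every $\delta < 1$ there exists a free subgroup $F \subseteq \Gamma$ with a finite basis $\mathcal{B}$, distinct elements $a,b \in \mathcal{B}$, and a non-empty subset $\mathcal{B}_0 \subseteq \mathcal{B} \setminus \{a,b\}$, with the following properties:
\begin{enumerate}
\item The limit set of $F_0 := \langle \mathcal{B}_0 \rangle$ has Hausdorff dimension $> \delta$.
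\item For every $R > 0$ there exists $M \in \mathbf{N}$ such that, if $f \in F$, $g \in \Gamma$, and $\dist(fa^io,gFo) \leq R$ for all $0 \leq i \leq M$, then $g \in F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hat S$ be the $\ZZ$-cover of $S$ dual to a non-separating simple closed geodesic. The lifts of this geodesic cut $\hat S$ into a chain of isometric compact blocks $B_j$, $j \in \ZZ$. For $n \geq 3$ let
\[
Y := B_1 \cup \dots \cup B_n, \quad Y_0 := B_1 \cup \dots \cup B_{n-1}, \quad Y_1 := B_2 \cup \dots \cup B_n.
\]
Let $\tilde Y \subseteq \HH$ be a component of the preimage of $Y$. It is convex, and its stabilizer in $\pi_1(\hat S)$ is the free group $F := \pi_1(Y)$. The subgroup $F_0 := \pi_1(Y_0)$ is a free factor of $F$ of corank $-\chi(S) \geq 2$. Extend a basis $\mathcal{B}_0$ of $F_0$ to a basis $\mathcal{B}$ of $F$, and let $a,b$ be two of the new elements.

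The surface $F_0 \backslash \HH$ is $Y_0$ with two funnels attached. Consider the function equal to $1$ on $Y_0$ which decays linearly to $0$ across a collar of width $1$ in each funnel. Its Rayleigh quotient is $O(1/n)$. By work of Patterson and Sullivan \cite{P76,S87}, if the bottom of the spectrum of a convex cocompact surface is less than $1/4$, then it equals $s(1-s)$, where $s > 1/2$ is the Hausdorff dimension of the limit set. Thus (1) holds for $n$ large.

Let $V_0,V_1 \subseteq H_1(Y;\RR)$ be the images of the homology of $Y_0$ and $Y_1$. Both are proper subspaces, and together they span $H_1(Y;\RR)$ because $Y_0 \cap Y_1$ is connected. Hence $V_0 \not\subseteq V_1$. The class of $a$ is not in $V_0$. Replacing $a$ by $au$ for a suitable $u \in F_0$, we may assume that it is not in $V_1$ either. The two boundary curves of a block are homologous, so the closed geodesic of $a$ in $Y$ must meet the interiors of both $B_1$ and $B_n$.

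Suppose that $a^l \in gFg^{-1}$ for some $l \neq 0$ and $g \in \Gamma$. Then the axis of $a$ lies in $\tilde Y \cap g\tilde Y$. The set $g\tilde Y$ projects to $B_{1+j} \cup \dots \cup B_{n+j}$, where $j \in \ZZ$ is the deck transformation induced by $g$. By the previous paragraph $j = 0$. Thus $g \in \pi_1(\hat S)$ and $g\tilde Y = \tilde Y$, that is, $g \in F$.

To prove (2), let $M$ be the number of elements $h \in \Gamma$ with $|h| \leq R$. By hypothesis $fa^i \in gFh_i$ with $|h_i| \leq R$ for $0 \leq i \leq M$. Two of the $h_i$ coincide, so $fa^lf^{-1} \in gFg^{-1}$ for some $l \neq 0$. It follows that $f^{-1}g \in F$.
\end{proof}

Fix such a group $F$, and conjugate $\Gamma$ so that $a = \mathrm{diag}(\mu,\mu^{-1})$ with $\mu > 1$. Let $X$ be the Cayley tree of $(F,\mathcal{B})$ and $|u|_F$ be the word length of $u \in F$. The constants implicit in the notation $\ll$, $\asymp$, and $O(\cdot)$ may depend on $\Gamma$ and $(F,\mathcal{B})$.

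The group $F$ is convex cocompact, so its orbit map is a quasi-isometric embedding. In particular $1 + \log\|u\| \asymp 1 + |u|_F$, and we may identify the space $\partial F$ of infinite reduced words with the limit set of $F$. By the Morse lemma \cite[III.H.1.7]{BH99}, there exists $R_0 > 0$ such that the orbit points along any geodesic of $X$ are within Hausdorff distance $R_0$ of the geodesic of $\HH$ with the same endpoints. Together with (\ref{eq:busemann}) this gives
\begin{equation}
\label{eq:mult}
\|uu'\| \asymp \|u\| \cdot \|u'\|, \qquad \|uy\| \asymp \|u\| \cdot \|y\|,
\end{equation}
for $u,u' \in F$ and $y \in \V$ with $[y] \in \partial F$, whenever the concatenations $uu'$ and $u[y]$, respectively, are reduced.

\subsection*{Detours of prescribed length.} Fix non-empty compact sets $K \subseteq \partial F_0$ and $J \subseteq [1,2]$, and let
\[
\K := \{ y \in \V \colon [y] \in K, \ \|y\| \in J \}.
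\]
Choose a sequence $(\zeta_k,s_k)_{k \geq 1}$ in $K \times J$ having every point of $K \times J$ as a subsequential limit. Let $t_k \in F_0$ consist of the first $k$ letters of $\zeta_k$.

Let $M$ be the constant given by Proposition \ref{prop:free} for $R := 3R_0+2$. Let $m_i := 4(M+i)+1$ and consider the words
\[
w := a^{m_1} b\, a^{m_2} b\, a^{m_3} \cdots \in \partial F, \qquad w_i := a^{m_1} b\, a^{m_2} \cdots b\, a^{m_i} \in F.
\]
Let $v \in \V$ be the unit vector with $[v] = w$. This is the horocycle we will study. The direction of $w_i^{-1}v$ begins with the letter $b$, and (\ref{eq:mult}) gives $\|w_i^{-1}v\| \asymp \|w_i\|^{-1}$.

\begin{proposition}
\label{prop:bridges}
For every $\epsilon > 0$ there exist integers $i_1 < i_2 < \cdots$ and words
\[
\tau_k = b\,a^{p}\, z_1 a^{n_1}\, z_2 a^{n_2} \cdots z_Q\, a^{n_Q}\, b, \qquad z_l \in \{ b, \ ba^hb \},
\]
where $p,h,Q,n_l,z_l$ depend on $k$, with the following properties:
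\begin{enumerate}
\item The exponents $p$ and $h$ are even and $\geq k$. The exponents $n_l$ are $\geq \max\{k,M\}$ and congruent to $3$ modulo $4$, and they are pairwise distinct as $k$ and $l$ vary.
\item The elements $r_k := t_k \tau_k w_{i_k}^{-1}$ satisfy $\left| \log\|r_kv\| - \log s_k \right| \leq 2/k$.
\item If $E_k$ is the largest exponent of $a$ in $w_{i_k},\tau_1,\dots,\tau_k$, then
\[
k + E_k \leq \epsilon \cdot |\tau_k|_F, \qquad \|\tau_k\| \geq \|t_k\|^2.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The coordinate axes of $\RR^2$ have directions $a^{\infty}$ and $a^{-\infty}$. Hence the matrix entries $b_{11},b_{12},b_{21}$ of $b$ are non-zero. By compactness, the first coordinate $y_1$ of any vector $y$ whose direction is a point of $\partial F$ beginning with $b$ satisfies $|y_1| \asymp \|y\|$. In particular, for even $h > 0$ we can define
\[
\theta_h := \log\left| \frac{(ba^hb)_{11}}{b_{11}} \right| = h\log\mu + \log\left| b_{11} + \frac{b_{12}b_{21}}{b_{11}} \cdot \mu^{-2h} \right|.
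\]
These numbers take infinitely many values in the circle $\RR/(2\log\mu)\ZZ$.

We construct $\tau_k$ and $i_k$ by induction on $k$. Only finitely many points of the circle generate a subgroup which is not $1/k$-dense. We can therefore fix an even $h \geq k$ and an integer $j_0 \geq 1$ such that the multiples $j\theta_h$, $0 \leq j \leq j_0$, are $1/k$-dense. Given such a $j$, let $z_l := ba^hb$ for $l \leq j$ and $z_l := b$ for $l > j$.

Let $n_* \equiv 3 \pmod 4$ be larger than $k$, $M$, and all exponents in $\tau_1,\dots,\tau_{k-1}$, and let $n_l := n_* + 4l$. Note that $\mu^{-n}a^n \to \mathrm{diag}(1,0)$ as $n \to \infty$. Hence, if $n_*$ is large enough, then for every $p \geq n_*$, every $0 \leq j \leq j_0$, and every $y$ whose direction begins with $b$,
\begin{equation}
\label{eq:tune}
\Big| \log\| t_k b a^p z_1 a^{n_1} \cdots z_{j_0} a^{n_{j_0}} y \| - \big( p\log\mu + j\theta_h + \log|y_1| + \kappa \big) \Big| \leq \frac1k,
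\end{equation}
where $\kappa := \log\|t_kb(1,0)^{\mathsf T}\| + j_0\log|b_{11}| + (n_1 + \dots + n_{j_0})\log\mu$. Fix such an $n_*$.

Now let $Q > j_0$ be large. For the rest of this proof, implicit constants may depend on all previous choices, but not on $Q$. Let $u := ba^{n_{j_0+1}} \cdots ba^{n_Q}b$ and $y(i) := uw_i^{-1}v$. The direction of $y(i)$ begins with $b$, so $|y(i)_1| \asymp \|u\|/\|w_i\|$. Let $i_k$ be the least $i$ such that
\begin{equation}
\label{eq:least}
n_*\log\mu + j_0|\theta_h| + \log|y(i)_1| + \kappa \leq -1.
\end{equation}
As $\log\|u\| \asymp Q^2$ and $\log\|w_i\| \asymp i^2$, we have $i_k \asymp Q$. As $\log\|w_i\| - \log\|w_{i-1}\| = O(i)$, minimality gives $\log|y(i_k)_1| = O(Q)$.

Choose $0 \leq j \leq j_0$ and an even integer $p$ such that
\[
\big| p\log\mu + j\theta_h + \log|y(i_k)_1| + \kappa - \log s_k \big| \leq 1/k.
\]
Then $p = O(Q)$, and $p \geq n_*$ by (\ref{eq:least}). This defines $\tau_k$. Property (1) is clear, and property (2) follows from (\ref{eq:tune}). Finally, $E_k = O(Q)$ while $|\tau_k|_F \geq Q^2$. Thus property (3) and the inequality $i_k > i_{k-1}$ hold once $Q$ is large enough.
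\end{proof}

\subsection*{The subgroup.} Let $T_0 \subseteq X$ be the union of the ray from $1$ to $w$ and the segments from $1$ to $t_k$, $k \geq 1$. Let $\G$ be the labeled graph obtained from $T_0$ by attaching, for each $k$, a new path from $t_k$ to $w_{i_k}$ with label $\tau_k$. We call this path the $k$-th \emph{bridge}.

The vertices $t_k$ are distinct and have no edge labeled $b$ in $T_0$. The vertices $w_{i_k}$ are distinct and have no incoming edge labeled $b$ in $T_0$. Thus no two edges of $\G$ with the same label enter, or leave, the same vertex. As in \cite{St83}, it follows that reduced paths of $\G$ have reduced labels, and that reading labels identifies $\pi_1(\G,1)$ with
\[
\Lambda := \langle r_1,r_2,\dots \rangle \subseteq F.
\]
Moreover, $\G = \Lambda \backslash T$ for a $\Lambda$-invariant subtree $T \subseteq X$ containing $T_0$. Let $C \subseteq \HH$ be the closed convex hull of the set $To$ of orbit points of vertices of $T$. The convex hull of $To$ is a union of triangles with vertices in $To$, so $C$ lies in the $(R_0+1)$-neighborhood of $To$.

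A \emph{run} is a connected component of the union of the edges of $\G$ labeled $a$. It is a segment whose interior vertices have degree two. We say that a subword $a^{\pm m}$ of a reduced word is \emph{flanked} if it is preceded and followed by letters other than $a^{\pm1}$. In the label of a path of $\G$, a flanked subword corresponds to a whole run. By construction there are finitely many runs of each length. There is at most one run of each odd length, and runs of odd length have length $\geq M$.

\begin{proposition}
\label{prop:sc}
If $\epsilon > 0$ is small enough, then $(\Lambda,C)$ has small cancellation.
\end{proposition}

\begin{proof}
The implicit constants in this proof do not depend on $\epsilon$. Let $r \in \Lambda \setminus \{1\}$. Its axis in $X$ projects to a cyclically reduced loop of $\G$, which must cross a bridge. Let $k$ be the largest index of a bridge it crosses. The loop lies in the subgraph $\G_k$ formed by the first $k$ bridges and the segments of $T_0$ joining $1$ to their endpoints. Its length is at least $|\tau_k|_F$, so
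\begin{equation}
\label{eq:long}
\ell(r) \gg |\tau_k|_F \geq (k+E_k)/\epsilon.
\end{equation}
This gives condition (a).

Let $g \in \Gamma \setminus \Lambda$, and suppose that a segment of length $L$ of the axis of $r$ in $\HH$ lies in the $1$-neighborhood of $gC$. Choose vertices of the axis of $r$ in $X$ whose orbit points are within $R_0$ of the endpoints of this segment, and let $\beta \subseteq T$ be the path between them. All orbit points along $\beta$ are within $2R_0$ of the segment, hence within $R$ of $gTo$. Choose $R' = O(1)$ so that $|u|_F \leq R'$ for all $u \in F$ with $|u| \leq R$. Let $\beta'$ be the path, possibly empty, obtained by deleting $R'$ edges from each end of $\beta$. Then $L \ll 1 + \mathrm{length}(\beta')$.

We claim that the label of $\beta'$ has no flanked subword $a^{\pm m}$ with $m$ odd. Otherwise $m \geq M$, so $g \in F$ by Proposition \ref{prop:free}. The endpoints of $\beta$ are then within distance $R'$ of the subtree $gT \subseteq X$, so $\beta' \subseteq gT$. Thus $\beta'$ and $g^{-1}\beta'$ are paths in $T$ with the same label. Along the flanked subword, both project to the unique run of length $m$, and they cross it in the same direction. Hence $g^{-1}x \in \Lambda x$ for some vertex $x$ of $X$. This contradicts $g \notin \Lambda$ and proves the claim.

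Deleting the interiors of the runs of odd length from $\G_k$ leaves a union of trees of diameter $O(k+E_k)$. By the claim, the projection of $\beta'$ is a reduced path in one of these trees, extended at each end by at most one run. Thus $L \ll k+E_k \ll \epsilon \cdot \ell(r)$ by (\ref{eq:long}). This gives condition (b).
\end{proof}

From now on fix $\epsilon$ as in Proposition \ref{prop:sc}. We next determine the closure of $\Lambda v$.

\begin{proposition}
\label{prop:lambda}
For every $A \geq 1$ there exists a finite set $\Phi \subseteq \Lambda$ such that every $r \in \Lambda$ with $\|rv\| \leq A$ is of the form $\phi$ or $\phi r_k$, with $\phi \in \Phi$ and $k \geq 1$. Consequently,
\[
\inf_{r \in \Lambda} \|rv\| > 0, \qquad \overline{\Lambda v} = \Lambda v \cup \Lambda \K.
\]
\end{proposition}

\begin{proof}
Suppose $r \neq 1$, and let the $k$-th bridge be the last one crossed by the reduced loop at $1$ representing $r$. If it is crossed backwards, the reduced word of $r$ ends in $t_k^{-1}$. Then $rw$ is reduced, so $\|r\| \ll A$ by (\ref{eq:mult}). There are finitely many such $r$.

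Otherwise $r = u\tau_kw_{i_k}^{-1}$, where $u$ labels a reduced path from $1$ to $t_k$ and $u\tau_k$ is reduced. Write $u = u'u''$ and $t_k = t'u''$, where $u''$ is the longest common suffix. Then $r = u'(t')^{-1}r_k$. Applying (\ref{eq:mult}) to $rv$ and $r_kv$, and using $\|r_kv\| \asymp 1$, we get
\[
\|rv\| \asymp \|u\|/\|t_k\| \asymp \|u'\|/\|t'\|.
\]
If $t' = 1$, then $\|u'\| \ll A$. If $t' \neq 1$, then $u'$ labels a reduced path from $1$ to $t'$ whose last edge is not the edge of $T_0$ joining $t'$ to its parent. Followed backwards, this path moves away from $1$ in $T_0$ until it enters a bridge. Hence it crosses the $j$-th bridge for some $j$ such that $t'$ is a prefix of $t_j$. Thus
\[
\|u'\| \gg \|\tau_j\| \geq \|t_j\|^2 \gg \|t'\|^2.
\]
It follows that $\|t'\| \ll A$ and $\|u'\| \ll A^2$. In both cases $u'(t')^{-1}$ belongs to a finite subset of $\Lambda$, which proves the first statement.

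The direction of $r_kv$ shares its first $k$ letters with $\zeta_k$, and $\|r_kv\|/s_k \to 1$. Hence the sequence $(r_kv)$ is precompact in $\V$ and its set of subsequential limits is $\K$. The remaining statements follow.
\end{proof}

\subsection*{Bounded defects.} Let $N$ be the normal closure of $\Lambda$ in $\Gamma$. We now show that the elements of $N$ relevant to the closure of $Nv$ are obtained from elements of $\Lambda$ by boundedly many bounded insertions.

\begin{proposition}
\label{prop:defects}
For every $A \geq 1$ there exists $A' \geq 1$ with the following property. For every $n \in N$ with $\|nv\| \leq A$ there exist $r \in \Lambda$, $i \geq 1$, $0 \leq q \leq A'$, a decomposition of the reduced word of $rw_i$ into possibly empty subwords $u_0,\dots,u_q$, and elements $e_1,\dots,e_q \in \Gamma$ with $|e_l| \leq A'$, such that
\[
nw_i = u_0e_1u_1 \cdots e_qu_q, \qquad \|u_0\| \cdots \|u_q\| \cdot \|w_i^{-1}v\| \leq A'.
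\]
\end{proposition}

\begin{proof}
In this proof implicit constants may depend on $A$ and $\Lambda$. By (\ref{eq:busemann}) we can fix $i$ with $|nw_i| \leq |w_i| + 2\log A + 1$. Apply Corollary \ref{cor:move} repeatedly, with $W = w_i$, starting from $\gamma = nw_i$. Each step lowers $|\gamma|$ by at least $1$, so after some number $q$ of steps we reach an element $rw_i$ with $r \in \Lambda$. By Proposition \ref{prop:lambda},
\[
1 \ll \|rv\| \leq \|rw_i\| \cdot \|w_i^{-1}v\| \ll \|rw_i\|/\|w_i\|.
\]
Hence $|nw_i| - |rw_i| = O(1)$. Thus $q = O(1)$, and $\Delta = O(1)$ at every step.

We now undo the steps one at a time, starting from the reduced word of $rw_i$. Suppose $\gamma' = u_0e_1u_1 \cdots e_su_s$ has the required form, and let $\gamma = geg^{-1}\gamma'$ be the preceding element. By Corollary \ref{cor:move}, $|e| = O(1)$ and $|g| + |g^{-1}\gamma'| \leq |\gamma'| + O(1)$. As triangles are thin, $go$ is within $O(1)$ of $[o,\gamma'o]$. This segment is in turn within $O(1)$ of the broken geodesic through the orbit points of the partial products of $u_0e_1u_1 \cdots e_su_s$, because the latter has $O(1)$ sides.

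The sides corresponding to the $e_l$ have length $O(1)$, and the Morse lemma applies to the others. Hence there exist an index $l$, a decomposition $u_l = u'u''$ into subwords, and $f \in \Gamma$ with $|f| = O(1)$, such that $g = u_0e_1 \cdots e_l\, u'f$. Then
\[
\gamma = u_0e_1 \cdots e_l \, u' \, (fef^{-1}) \, u'' \, e_{l+1} \cdots e_su_s
\]
also has the required form. As there are $O(1)$ steps, all constants stay bounded.

Finally, (\ref{eq:mult}) gives $\|u_0\| \cdots \|u_q\| \ll \|rw_i\| \leq \|nw_i\| \ll \|w_i\| \asymp \|w_i^{-1}v\|^{-1}$.
\end{proof}

\subsection*{The orbit closure.} We can now bound $\overline{Nv}$ from both sides. Part (3) of the next theorem is parallel to the analysis in \cite{FLM24} of $\ZZ$-covers whose minimizing lamination is a multicurve. In both cases, having only countably many geometric limits allows only countably many changes of length.

\begin{theorem}
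\label{theo:closure}
The closure $\Omega$ of $Nv$ in $\V$ has the following properties:
\begin{enumerate}
\item $\K \subseteq \Omega$.
\item Every $x \in \Omega$ satisfies $[x] \in \Gamma \cdot (K \cup \{w\})$.
\item If $K = \{c^\infty\}$ for some $c \in \mathcal{B}_0$, then there exists a countable set $\mathcal{D} \subseteq (0,\infty)$ such that every $x \in \Omega$ satisfies $\|x\| \in \mathcal{D} \cdot J$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Proposition \ref{prop:lambda}. Let $x \in \Omega$, write $x = \lim_{j} n_jv$ with $n_j \in N$, and apply Proposition \ref{prop:defects} to each $n_j$ with a common value of $A$. We omit the index $j$ from the resulting data $r,i,q,u_l,e_l$. After passing to a subsequence we may assume the following:
\begin{itemize}
\item The number $q$ and the elements $e_l$ are constant.
\item For each $l$, either $u_l$ is constant, or both $u_l$ and $u_l^{-1}$ converge to points of $\partial F$.
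\item The unit vectors $w_i^{-1}v/\|w_i^{-1}v\|$ converge to a vector $y$.
\item The numbers $\|u_0\| \cdots \|u_q\| \cdot \|w_i^{-1}v\|$ converge to a number $\rho$.
\end{itemize}
Then $u_l/\|u_l\|$ converges to a matrix $P_l$ of norm one. If $u_l$ is constant, $P_l$ is a multiple of $u_l$. Otherwise $P_l$ has rank one, with image $\lim u_l$ and kernel $\lim u_l^{-1}$, and these two directions determine it. We obtain
\begin{equation}
\label{eq:limits}
x = \rho \cdot P_0e_1P_1 \cdots e_qP_q \, y, \qquad x' := \lim rv = \rho \cdot P_0P_1 \cdots P_q \, y.
\end{equation}
By Proposition \ref{prop:lambda}, $x'$ is non-zero and belongs to $\Lambda v \cup \Lambda\K$.

If no $P_l$ has rank one, then $[x]$ and $[x']$ both lie in the $\Gamma$-orbit of $[y]$. Otherwise they both lie in the $\Gamma$-orbit of the image of the first $P_l$ of rank one. In either case $[x] \in \Gamma \cdot [x']$, which proves (2).

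Now suppose $K = \{c^\infty\}$, so that $t_k = c^k$ and $T_0$ is a line with ends $c^\infty$ and $w$. We claim that the image and kernel of every $P_l$ of rank one belong to the countable set
\[
\mathcal{E} := F \cdot \{ w, \ a^{\infty}, \ a^{-\infty}, \ c^{\infty}, \ c^{-\infty} \}.
\]
As $\|rv\| \leq A'$, Proposition \ref{prop:lambda} shows that the reduced path of $\G$ from $1$ with label $rw_i$ crosses bridges a bounded number of times. Hence the image or kernel in question is a limit $\eta \in \partial F$ of labels of reduced paths with boundedly many bridge crossings. Passing to a subsequence, there are two cases.

Suppose first that the initial vertices of these paths coincide. Then $\eta$ labels an infinite reduced path with finitely many bridge crossings. This path eventually stays in $T_0$, so $\eta \in F \cdot \{w,c^\infty\}$.

Suppose instead that the initial vertices leave every finite set. The graph $\G$ is locally finite and has finitely many runs of each length, so $\eta$ has no flanked subword $a^{\pm m}$. Thus $\eta$ either ends in $a^{\pm\infty}$ or has finitely many letters $a^{\pm1}$. A reduced path of $\G$ with no edges labeled $a$ has at most two edges labeled $b$, and its other edges are labeled $c$. So in the latter case $\eta$ ends in $c^{\pm\infty}$. This proves the claim.

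The direction $[y]$ is either $w_i^{-1}w$ for some $i$ or $ba^\infty$, so it also lies in $\mathcal{E}$. Thus the data $q$, $e_l$, $P_l$, $y$ range over a countable set independent of $x$. By (\ref{eq:limits}), so does the ratio $\|x\|/\|x'\|$. As $K$ is a single point, the norms of the vectors in $\Lambda v \cup \Lambda\K$ lie in a countable union of dilates of $J$. This proves (3).
\end{proof}

\subsection*{Proofs of the main results.} It remains to choose the sets $K$ and $J$.

\begin{proof}[Proof of Theorem \ref{theo:main}]
We take $\Sigma := N \backslash \HH$. By (\ref{eq:dual}), it is enough to arrange that $\dimH(\Omega) = d-1$. Choose $F$ as in Proposition \ref{prop:free} with $\delta := d-2$.

If $1 \leq d \leq 2$, let $K := \{c^\infty\}$ for some $c \in \mathcal{B}_0$, and let $J \subseteq [1,2]$ be a non-empty compact set of Hausdorff dimension $d-1$. By Theorem \ref{theo:closure}, $\Omega$ contains an isometric copy of $J$ and is contained in a countable union of similar copies of $J$. Thus $\dimH(\Omega) = d-1$.

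If $2 < d < 3$, let $J := [1,2]$. The limit set of $F_0$ has infinite $(d-2)$-dimensional Hausdorff measure, so it contains a compact set $K$ for which this measure is positive and finite \cite[Theorem 4.10]{F03}. By Theorem \ref{theo:closure}, $\Omega$ contains $\K$, which has dimension $d-1$. It is also contained in the cone over $\Gamma \cdot (K \cup \{w\})$, which has the same dimension because $\Gamma$ is countable and acts smoothly on $\partial\HH$. Thus $\dimH(\Omega) = d-1$.
\end{proof}

For Theorem \ref{theo:gap} we use a criterion of Eberlein \cite{E77} and Dal'Bo \cite{D00}. Let $g_t$ be the geodesic flow and $\pi \colon T^1\Sigma \to \Sigma$ be the projection. If the limit set of $\Sigma$ is the whole circle, then the horocycle orbit of $x \in T^1\Sigma$ fails to be dense if and only if the non-decreasing function
\[
\psi_x(t) := t - \dist_\Sigma(\pi(x),\pi(g_tx)), \qquad t \geq 0,
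\]
is bounded. This applies to the covers in Theorem \ref{theo:gap}, since a non-trivial normal subgroup of $\Gamma$ has the same limit set as $\Gamma$. The first step of the proof is close to the result of Falk and Matsuzaki \cite[Theorem 5.1]{FM18} that Myrberg limit points are horospherical for every non-trivial normal subgroup. The second is a standard porosity argument.

\begin{proof}[Proof of Theorem \ref{theo:gap}]
Let $\ell$ be the length of a closed geodesic of $\Sigma$. The set of $x \in T^1\Sigma$ with $\dist_\Sigma(\pi(x),\pi(g_\ell x)) < \ell/2$ is open, non-empty, and invariant under the deck group. It is therefore the preimage of a non-empty open set $\mathcal{O} \subseteq T^1S$. If $g_tx$ projects into $\mathcal{O}$, then $\psi_x(t+\ell) > \psi_x(t) + \ell/2$. So if the horocycle orbit of $x$ is not dense, the projection of $g_tx$ avoids $\mathcal{O}$ for all large $t$.

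The boundedness of $\psi_x$ depends only on the forward endpoint of a lift of $x$ to $T^1\HH$. Let $E \subseteq \partial\HH$ be the set of endpoints for which it holds. The set of points with non-dense orbit has dimension at most $2 + \dimH(E)$, so it is enough to show that $\dimH(E) < 1$.

Let $(x_s)_{s \in \RR}$ be an unstable horocycle in $T^1\HH$. Its forward endpoints smoothly parametrize the complement of a point in $\partial\HH$. In this coordinate $E$ is contained in the union over $n \in \mathbf{N}$ of the sets
\[
E(n) := \{ s \in \RR \colon \text{the projection of } g_tx_s \text{ avoids } \mathcal{O} \text{ for all } t \geq n \}.
\]
The unstable horocycle flow on the compact space $T^1S$ is minimal \cite{H36}. Hence there exist $L > \eta > 0$ such that every unstable horocycle segment of length $L$ has a subsegment of length $\eta$ inside $\mathcal{O}$. The map $g_t$ expands unstable horocycles by the factor $e^t$. Thus every interval $I \subseteq \RR$ of length $\leq Le^{-n}$ has a subinterval of length $(\eta/L) \cdot |I|$ disjoint from $E(n)$.

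Fix an integer $m > 2L/\eta$. If any such $I$ is divided into $m$ equal parts, at most $m-1$ of them meet $E(n)$. Iterating, we get $\dimH(E(n)) \leq \log(m-1)/\log m < 1$, and this bound does not depend on $n$.

Finally, no point of a proper orbit closure has a dense orbit, which gives the last statement of the theorem.
\end{proof}

\subsection*{Further remarks.} The gap $\sigma$ in Theorem \ref{theo:gap} necessarily depends on the cover: by Theorem \ref{theo:main}, it is not bounded away from zero over the regular covers of any fixed closed surface. At the other extreme, taking $K = \{c^\infty\}$ and $J = \{1\}$ in Theorem \ref{theo:closure} gives an orbit closure which is a countable union of horocycles.

\begin{thebibliography}{DFLM25}

\bibitem[BH99]{BH99} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss., vol. 319, Springer, 1999.

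\bibitem[Dal00]{D00} F.~Dal'Bo, \emph{Topologie du feuilletage fortement stable}, Ann. Inst. Fourier \textbf{50} (2000), 981--993.

\bibitem[DFLM25]{DFLM25} F.~Dal'Bo, J.~Farre, O.~Landesberg, and Y.~Minsky, \emph{Weaving geodesics and new phenomena in horocyclic dynamics}, arXiv:2510.24609.

\bibitem[Ebe77]{E77} P.~Eberlein, \emph{Horocycle flows on certain surfaces without conjugate points}, Trans. Amer. Math. Soc. \textbf{233} (1977), 1--36.

\bibitem[Fal03]{F03} K.~Falconer, \emph{Fractal geometry: mathematical foundations and applications}, second ed., Wiley, 2003.

\bibitem[FLM23]{FLM23} J.~Farre, O.~Landesberg, and Y.~Minsky, \emph{Minimizing laminations in regular covers, horospherical orbit closures, and circle-valued Lipschitz maps}, arXiv:2306.14296.

\bibitem[FLM24]{FLM24} J.~Farre, O.~Landesberg, and Y.~Minsky, \emph{Classification of horocycle orbit closures in $\ZZ$-covers}, arXiv:2409.10004.

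\bibitem[FM18]{FM18} K.~Falk and K.~Matsuzaki, \emph{On horospheric limit sets of Kleinian groups}, arXiv:1806.01205.

\bibitem[Gre60]{G60} M.~Greendlinger, \emph{Dehn's algorithm for the word problem}, Comm. Pure Appl. Math. \textbf{13} (1960), 67--83.

\bibitem[Gro03]{Gr03} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem[Gru15]{Gru15} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2051--2078.

\bibitem[Hed36]{H36} G.~A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. \textbf{2} (1936), 530--542.

\bibitem[LS07]{LS07} F.~Ledrappier and O.~Sarig, \emph{Invariant measures for the horocycle flow on periodic hyperbolic surfaces}, Israel J. Math. \textbf{160} (2007), 281--315.

\bibitem[Ols93]{O93} A.~Yu. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. \textbf{3} (1993), 365--409.

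\bibitem[Pat76]{P76} S.~J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976), 241--273.

\bibitem[Sta83]{St83} J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem[Sul87]{S87} D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. \textbf{25} (1987), 327--351.

\end{thebibliography}

\end{document}
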